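\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\slack}{\mathrm{slack}}
\newcommand{\head}{\mathrm{head}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\bU}{\boldsymbol{U}}
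\newcommand{\pparagraph}[1]{\medskip\noindent{\bf #1}}

\title{Fooling polytopes over integer grids\\ with inverse-polynomial error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{$m$-facet polytope} is the solution set of $m$ linear inequalities with arbitrary real coefficients. We construct an explicit pseudorandom generator that $\delta$-fools every such polytope over the grid $\{0,\dots,q-1\}^n$ with seed length $\polylog(nmq/\delta)$, for every $q\ge\polylog(nm/\delta)$. To our knowledge, all earlier generators with seed length polylogarithmic in $m$ paid a polynomial in $1/\delta$. Consequently the fraction of feasible points of any integer program whose variables have at least polylogarithmic range can be estimated to inverse-quasipolynomial accuracy in deterministic quasipolynomial time. The Boolean cube, $q=2$, is not covered and remains open.

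The analysis uses neither a mollifier nor the Lindeberg method. We show that at almost every lattice point of a polytope, the nearly tight constraints are close to a subspace of polylogarithmic dimension. The proof combines an anticoncentration bound for polytopes of very small Gaussian measure with a way of keeping sublattices smooth under repeated conditioning.
\end{abstract}

\section{Introduction}

A \emph{halfspace} is a set $\{x: a\cdot x\le b\}$, and an \emph{$m$-facet polytope} is an intersection of at most $m$ halfspaces. Let
\[
\Omega=\prod_{i=1}^n\{0,1,\dots,q_i-1\}
\]
be a box of integer points. The points of $\Omega$ in a polytope are the feasible solutions of a bounded integer program. We study how few random bits suffice to estimate their number without looking at the program.

\begin{definition}[Pseudorandom generator]
A map $\Gen:\{0,1\}^r\to\Omega$ \emph{$\delta$-fools} a set $P$ if the probability that it sends a uniform seed into $P$ is within $\delta$ of $|P\cap\Omega|/|\Omega|$. The number $r$ is the \emph{seed length}. The generator is \emph{explicit} if it runs in deterministic time polynomial in $r$ and the length of its output.
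\end{definition}

A random map fools all $m$-facet polytopes with a seed logarithmic in $n$, $m$ and $1/\delta$ (for $q_i\le 2^{\poly(n)}$). The natural goal for explicit constructions is a seed polylogarithmic in all three.

\subsection{Prior work}

\pparagraph{Few halfspaces.} For one halfspace, the dependence on $\delta$ is well understood. Meka and Zuckerman \cite{MZ13} obtained seed length $O(\log n+\log^2(1/\delta))$ over the cube, and Gopalan, Kane and Meka \cite{GKM15} came within a doubly logarithmic factor squared of optimal. Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ10} handled $m$ halfspaces under product distributions. Their seed is polylogarithmic in $1/\delta$ but at least linear in $m$.

\pparagraph{Many halfspaces.} Harsha, Klivans and Meka \cite{HKM12} achieved polylogarithmic dependence on $m$ for regular halfspaces. Servedio and Tan \cite{ST17} did so for halfspaces with integer weights at most $t$, with seed length $\poly(\log n,\log m,t,1/\delta)$, by bringing in generators for CNF formulas. O'Donnell, Servedio and Tan \cite{OST22} removed all conditions on the weights. Their seed length is $\poly(\log m,1/\delta)\cdot\log n$ over the cube, and they note that comparable bounds follow for grids. Chattopadhyay, De and Servedio \cite{CDS19} gave a generator in Gaussian space, and Qin, Yao, Zhao and Zhou \cite{QYZZ26} recently extended \cite{OST22} to thresholds of halfspaces. Each of these seeds is polynomial in $1/\delta$, so none is useful at error $1/n$.

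\pparagraph{Counting lattice points.} Kannan and Vempala \cite{KV97} gave a randomized approximation algorithm for polytopes that contain a ball of radius about $n\sqrt{\log m}$, where the count is close to the volume. Deterministic approximation schemes are known for knapsack problems with a constant number of constraints \cite{GKM10}. See \cite{DDH+26} for recent work on exact counting.

\subsubsection{A conceptual challenge}

The generators for many halfspaces are analyzed by smoothing the indicator of the polytope and giving up a layer around its boundary. If the layer has relative width $\lambda$, the error is at least about $\lambda$ and the seed is polynomial in $1/\lambda$. To do better one has to look inside this layer.

On a grid the layer can be as complicated as the original problem. A central hyperplane $\sum_i x_i=t$ contains about a $1/(q\sqrt n)$ fraction of $\{0,\dots,q-1\}^n$. For huge $M$, the inequalities
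\[
\sum_i x_i\ge t,\qquad M\Big(\sum_i x_i-t\Big)+w_j\cdot x\le b_j\quad(j=1,2,\dots)
\]
place an arbitrary polytope inside that hyperplane, and the construction can be nested. Such a set has essentially no volume, but it matters once $\delta\ll 1/(q\sqrt n)$. So the problem is not a discretized version of a continuous one.

\subsection{Our main result: polylogarithmic dependence on the error}

\begin{theorem}[PRG for polytopes over grids]\label{thm:grid}
There is an absolute constant $C'$ such that for all $n,m\ge1$, $\delta\in(0,1/4]$ and $q\ge(\log(nm/\delta))^{C'}$, there is an explicit generator with seed length $\polylog(nmq/\delta)$ that $\delta$-fools every $m$-facet polytope over $\{0,\dots,q-1\}^n$.
\end{theorem}

Nothing is assumed about the coefficients or the shape of the polytope. For instance, a $\polylog(n)$ seed fools quasipolynomially many constraints with inverse-quasipolynomial error, on variables of only $O(\log\log n)$ bits each. With $q=n$, a seed of length $n^{0.01}$ fools $2^{n^{\Omega(1)}}$ constraints with error $2^{-n^{\Omega(1)}}$.

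\pparagraph{Our most general result.} The sides of the box may differ.

\begin{theorem}[PRG for polytopes over boxes]\label{thm:box}
There is an absolute constant $C$ with the following property. Let $\delta\in(0,1/4]$, $Q=\max_i q_i$ and $L=\lceil\log(nmQ/\delta)\rceil$, and suppose that every $q_i\ge L^C$. Then there is an explicit generator with seed length $\poly(L)$ that $\delta$-fools every $m$-facet polytope over $\Omega$.
\end{theorem}

Enumerating the seeds gives the following.

\begin{corollary}
Under the same hypothesis, the fraction of points of $\Omega$ that satisfy $m$ given rational linear inequalities can be computed to within $\pm\delta$ deterministically, in time $2^{\poly(L)}$ times a polynomial in the input length.
\end{corollary}

\pparagraph{What we do not prove.} We would have liked to reach $q=2$, and we have not. On the cube, the setting of \cite{ST17,OST22}, our theorem says nothing. The range of the variables is used in Lemma~\ref{lem:step}, where noise of polylogarithmic size in each coordinate has to be negligible. Our exponents are large and have not been optimized, so for constant $\delta$ the generator of \cite{OST22} is better.

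\section{Our approach}

\subsection{The structure of our PRG}

We use the iterated restrictions of Ajtai and Wigderson \cite{AW89}. In each round a pseudorandom set $T$, containing a $1/\poly(L)$ fraction of the coordinates, is filled in by Nisan's generator \cite{Nis92}. A restricted polytope is again a polytope, so it suffices to analyze one round, with the coordinates outside $T$ truly random.

\subsection{Sketch of our analysis}

Call a point $x$ of the polytope \emph{deep} if the slack of every constraint at $x$ is not much smaller than the standard deviation of that constraint. Resampling $T$ moves a deep point too little to matter, except through a few large coefficients of each constraint. As in \cite{ST17,OST22}, those give rise to a small-depth circuit. But a $1/\poly(L)$ fraction of the points may fail to be deep.

Our main structural result is that all but a $2^{-\poly(L)}$ fraction of the points become deep \emph{once the values of $\poly(L)$ constraints are held fixed}. We call this list of constraints a \emph{certificate}. A short verification procedure searches for certificates and reads their values. Each of its accepting runs is a depth-three circuit times a small-space computation, and Nisan's generator fools such products.

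\subsubsection{New ingredients in our approach}

We first prove the structural result for a discrete Gaussian on $\Z^n$. We repeatedly refine a \emph{cell}, which is a piece of the polytope inside a coset of a sublattice.

\pparagraph{Thin and wide cells.} If some constraint is concentrated on the cell, we condition on its value, and the cell becomes denser in its coset. Otherwise we show that half of the cell is deep, and split the rest according to the first nearly tight constraint. The first kind of step raises the density and the second halves the remaining mass, so few steps are needed. The dichotomy resembles the flatness argument of Lenstra \cite{Len83}, but its cost is polylogarithmic in the dimension.

\pparagraph{Relative anticoncentration.} Nazarov's inequality \cite{Naz03} bounds the Gaussian measure of the boundary layer of a polytope. Our cells have very small measure, so we need the layer to be small \emph{relative to the cell}. Proposition~\ref{prop:relative} gives this whenever the barycenter is not too close to a facet.

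\pparagraph{Keeping the lattice smooth.} Fixing one integer linear form can silently fix many others, as the form with the multiplier $M$ above does. If we fixed each of those in turn, their number could grow geometrically. We instead fix integer vectors that are very close to the span of the current ones. Each of them halves a determinant, so their number grows only additively. This is an elementary relative of the canonical filtration of a lattice (see \cite{RS17}). The lattice that remains is smooth in the sense of Micciancio and Regev \cite{MR07}, and can be compared with a continuous Gaussian.

\section{Notation and preliminaries}

Logarithms are base 2, norms are Euclidean unless marked, and random variables are in bold. For a polytope $P=\{x:a_j\cdot x\le b_j\text{ for all }j\in[m]\}$ we write $\slack_j(x)=b_j-a_j\cdot x$. The orthogonal projection onto a subspace $V$ is $\Pi_V$.

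\pparagraph{Pseudorandomness.} We use two known results.

\begin{fact}[\cite{Nis92}]\label{fact:nisan}
There is an explicit generator with seed length $O(\log N\cdot\log(Nw))$ that $(1/w)$-fools every width-$w$ branching program reading $N$ bits once, in order.
\end{fact}

\begin{fact}[\cite{Bra10}, with the duality of \cite{Baz09}]\label{fact:braverman}
If $F$ is computed by a depth-three circuit of size $S$, then for every $\varepsilon>0$ there is a real polynomial $\varphi$ of degree $\polylog(S/\varepsilon)$ with $\varphi\le F$ pointwise and $\E[F-\varphi]\le\varepsilon$ under the uniform distribution.
\end{fact}

\pparagraph{Gaussian measure.} Let $\gamma$ be the standard Gaussian measure and $\bg\sim\gamma$. We use these standard facts.
\begin{itemize}
\item[(G1)] For convex $K,K'$ and $t\in[0,1]$, $\gamma((1-t)K+tK')\ge\gamma(K)^{1-t}\gamma(K')^t$ \cite{Pre73}.
\item[(G2)] $\Pr[\|\Pi_V\bg\|>\sqrt{\dim V}+t]\le e^{-t^2/2}$.
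\item[(G3)] For $\rho\in[0,1]$, the operator $U_\rho f(y)=\E f(\rho y+\sqrt{1-\rho^2}\,\bg)$ satisfies $\langle f,U_\rho f\rangle\ge(\E f)^2$, as the Hermite expansion shows.
\item[(G4)] $\gamma(S-v)\ge\gamma(S)^2e^{-\|v\|^2}$. This is Cauchy--Schwarz, since the likelihood ratio of a shift by $v$ has second moment $e^{\|v\|^2}$.
\end{itemize}

\pparagraph{Lattices.} The \emph{discrete Gaussian} on $\Z^n$ with center $c$ and width $s$ gives $x$ mass proportional to $e^{-\|x-c\|^2/2s^2}$. For a rational subspace $V$, let $\det V$ be the covolume of $V\cap\Z^n$ in $V$, with $\det\{0\}=1$. Its square is the Gram determinant of integer vectors, so $\det V\ge1$. For $z\in\Z^n\setminus V$,
\begin{equation}\label{eq:det}
\det(V+\R z)\le\det V\cdot\dist(z,V).
\end{equation}
The lattice $\Lambda=\Z^n\cap V^\perp$ has full rank in $V^\perp$, and its dual is $\Lambda^*=\Pi_{V^\perp}\Z^n$. Poisson summation states that for $y\in V^\perp$,
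\begin{equation}\label{eq:poisson}
\sum_{x\in\Lambda}e^{-\|x-y\|^2/2r^2}=c_{\Lambda,r}\sum_{w\in\Lambda^*}e^{-2\pi^2r^2\|w\|^2}\cos(2\pi\, w\cdot y),
\end{equation}
where $c_{\Lambda,r}>0$ does not depend on $y$.

\section{Our PRG and the statements of our main results}

Fix the data of Theorem~\ref{thm:box}. Since $Q\ge L^C\ge2^C$, we may treat $L$ as larger than any given constant. With $C_1$ a large absolute integer, set
\begin{gather*}
\zeta=2^{-L^2},\qquad B=C_1L^3,\qquad B'=B+L+1,\qquad R=C_1BL^4,\\
\ell=5RB',\qquad H=16L^2\ell,\qquad \Gamma=R^{202}.
\end{gather*}
Let $p$ be the largest power of $1/2$ that is at most $1/(64\ell^2\Gamma^2)$. Apart from $\zeta$, all these quantities are $\poly(L)$ or its reciprocal. Choose the integer $C$ so that $q_0:=L^C$ satisfies $q_0/L^2\ge R^{200}$.

One \emph{round} consists of two independent objects.
\begin{itemize}
\item A set $\bT\subseteq[n]$ whose indicators are $\ell$-wise independent with mean $p$.
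\item A point $\bz\in\Omega$. To draw it, generate $2\ell n$ bits by Fact~\ref{fact:nisan} with $w=2^{L^{C_2}}$, where $C_2$ is a large constant. Read the $i$-th block of $2\ell$ bits as an integer, and reduce it modulo $q_i$.
\end{itemize}
The generator $\Gen$ draws $t^*=L^2/p$ independent rounds. Coordinate $i$ takes its value from the first round whose set contains $i$, and is $0$ if there is none. This is explicit and uses $\poly(L)$ bits.

\subsection{Formal statements of our main results}

A \emph{sub-box} is the box on a subset of the coordinates. We keep the parameters above for all sub-boxes.

\begin{lemma}[One round]\label{lem:round}
Let $P$ be an $m$-facet polytope over a sub-box, containing a $\mu$ fraction of its points. Let $\bx$ agree with $\bz$ on $\bT$ and be independent and uniform elsewhere. Then $\Pr[\bx\in P]\ge\mu-O(\zeta)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:box} assuming Lemma~\ref{lem:round}]
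Let $\bx^{(t)}$ agree with $\Gen$ on the coordinates assigned in the first $t$ rounds and be uniform elsewhere. Condition on the first $t-1$ rounds and apply the lemma to the unassigned coordinates. This gives $\Pr[\bx^{(t)}\in P]\ge\Pr[\bx^{(t-1)}\in P]-O(\zeta)$. After all rounds, some coordinate is unassigned with probability at most $ne^{-L^2}$. So $\Gen$ underestimates every $m$-facet polytope by at most $O((t^*+n)\zeta)$.

Partition $\Omega\setminus P$ by the first violated constraint. On a finite set a strict inequality can be replaced by a weak one, so the parts are $m$-facet polytopes. Hence $\Gen$ overestimates $P$ by at most $O(m(t^*+n)\zeta)$. This is at most $\delta$, since $nm/\delta\le2^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
For large $C'$ we have $q\ge2^{C'}$, and both $(\log(nm/\delta))^C$ and $(2\log q)^C$ are at most $\sqrt q$. So $L^C\le(2\log(nm/\delta)\log q)^C\le q$, and Theorem~\ref{thm:box} applies.
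\end{proof}

The rest of the paper proves Lemma~\ref{lem:round}.

\section{Certificates}

\subsection{Reducing to bounded integer coefficients}

A polytope is in \emph{normal form} if $a_j\in\Z^n$, $b_j\in\Z+\frac12$ and $Q\|a_j\|_1+|b_j|\le2^B$ for all $j$. At every point of the box that lies in such a polytope, all slacks are in $[\frac12,2^B]$.

The next lemma uses the dissociated-set argument of inverse Littlewood--Offord theory \cite{TV09}. Weight bounds of this kind over the cube appear in \cite{DDFS14}.

\begin{lemma}\label{lem:normal}
Let $P$ be an $m$-facet polytope over a sub-box. There is an $m$-facet polytope in normal form whose points in the sub-box lie in $P$, and which loses at most a $\zeta$ fraction of the sub-box.
\end{lemma}

\begin{proof}
We treat each halfspace $a\cdot x\le b$ with loss $\beta=\zeta/m$. Let $\omega\ge0$ be the least length of a closed interval that contains $a\cdot\bx$ with probability at least $\beta$, for uniform $\bx$. Let $I$ be a maximal set of coordinates such that $|\sum_{i\in I}\epsilon_ia_i|>\omega$ for all nonzero $\epsilon\in\{0,\pm1\}^I$.

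Group the values of each coordinate into consecutive pairs, with at most one value left over. Condition on the coordinates outside $I$ and on the group of each coordinate in $I$. At most one remaining point has $a\cdot x$ in a given interval of length $\omega$. Each coordinate falls in a pair with probability at least $2/3$, so $\beta\le(2/3)^{|I|}$. Thus $k:=|I|=O(L^2)$.

By maximality, $a=\sum_{i\in I}a_iz_i+e$ with $z_i\in\{0,\pm1\}^n$ and $\|e\|_\infty\le\omega$. If $\omega>0$, round $e$ to $\frac{\omega}{4nQ}z_0$, where $z_0\in\Z^n$ and $\|z_0\|_\infty\le4nQ$. The resulting vector $a'$ has $|(a-a')\cdot x|\le\omega/4$ on the box. If $\omega=0$, take $a'=a$. The halfspace $a'\cdot x\le b-\omega/4$ is contained in the original one on the box. The points lost have $a\cdot x\in(b-\omega/2,b]$, so their probability is less than $\beta$.

The new halfspace is a threshold of a vector $y(x)$ of at most $k+1$ integer linear forms, each bounded by $N=4n^2Q^2$. Consider the system in $(\theta,t)$ that requires $\theta\cdot y(x)-t\le0$ at accepted points and $\theta\cdot y(x)-t\ge1$ at rejected points. It is feasible. By Cramer's rule and scaling, it has an integer solution bounded by $((k+2)N)^{k+2}=2^{O(L^3)}$. Adding $\frac12$ to $t$ gives the normal form.
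\end{proof}

\subsection{The certificate theorem}

Let $d_i=\lfloor q_i/q_0\rfloor$, so that $q_0d_i\le q_i\le2q_0d_i$. For $r\in\R^n$ put $\hat r=(d_ir_i)_i$. The \emph{tail norm} $\tau(r)$ is the norm of $\hat r$ after its $H$ entries of largest magnitude are deleted.

Fix a polytope in normal form. For $j\in[m]$ and $J\subseteq[m]$ with $|J|\le R$, a \emph{residual of $j$ modulo $J$} is a vector
\[
r=a_j-\sum_{i\in J}\alpha_ia_i,\qquad\alpha_i\in2^{-B'}\Z,\quad|\alpha_i|\le2^{B'}.
\]
Let $r_j(J)$ be one of least tail norm. The set $\calR$ of all residuals has size at most $2^{4RB'}$, so
\begin{equation}\label{eq:count}
|\calR|\cdot2^{-\ell}\le\zeta/4.
\end{equation}

\begin{definition}
A set $J$ with $|J|\le R$ is a \emph{certificate} for $x\in P$ if
\[
q_0\,\tau(r_j(J))\le\Gamma\cdot\slack_j(x)\qquad\text{for all }j\in[m].
\]
\end{definition}

\begin{theorem}[Almost every point has a certificate]\label{thm:cert}
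Let $P$ be in normal form over a sub-box. At most a $\zeta$ fraction of the points of the sub-box lie in $P$ and have no certificate.
\end{theorem}

We prove this in Section~\ref{sec:boxes}.

\section{A single round: proof of Lemma~\ref{lem:round}}

We need only a lower bound, so by Lemma~\ref{lem:normal} we may assume that $P$ is in normal form.

\subsection{Heads and tails}

For $r\in\calR$, let $\head(r)$ index the $H+1/p$ largest entries of $\hat r$ in magnitude. Every other entry has $\hat r_i^2\le p\,\tau(r)^2$. Call $T$ \emph{good} if
\[
\sum_{i\in T\setminus\head(r)}\hat r_i^2\le2\ell p\,\tau(r)^2\qquad\text{for all }r\in\calR.
\]
This is automatic for $r$ with $\tau(r)=0$. For any other $r$, the left side divided by $p\,\tau(r)^2$ is a sum of $\ell$-wise independent $[0,1]$-valued variables with total mean at most $1$. Its $\ell$-th moment is at most the number of partitions of $[\ell]$, hence at most $\ell^\ell$. By Markov's inequality and \eqref{eq:count}, $\bT$ is good with probability at least $1-\zeta$.

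Fix a good $T$, and define
\[
\err_r(x)=\sum_{i\in T\setminus\head(r)}r_i\Big(x_i-\frac{q_i-1}{2}\Big),\qquad e(r)=\frac{q_0\,\tau(r)}{4\Gamma}.
\]
Call $x$ \emph{typical} if $|\err_r(x)|\le e(r)$ for all $r\in\calR$. The $i$-th term ranges over an interval of length at most $2q_0|\hat r_i|$. So for uniform $\bx$, Hoeffding's inequality gives
\begin{equation}\label{eq:hoeffding}
\Pr[|\err_r(\bx)|>e(r)]\le2\exp\Big(-\frac1{64\ell p\Gamma^2}\Big)\le2e^{-\ell}.
\end{equation}
These probabilities sum to at most $\zeta$.

\subsection{A verifier}

The following deterministic procedure has $T$ built in and takes $x$ as input. Initially $J_0=\emptyset$ and all constraints are \emph{open}. For $t=1,\dots,B'$:
\begin{enumerate}
\item For each open $j$, let $r=r_j(J_{t-1})$. Close $j$ if $\slack_j(x)+\err_r(x)\ge e(r)$.
\item Let $J_t$ be the first set of size at most $R$, in a fixed order, such that
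\[
\tau(r_j(J_t))\le\tfrac12\,\tau(r_j(J_{t-1}))\qquad\text{for every open }j.
\]
Reject if there is no such set.
\end{enumerate}
At the end, accept if no constraint is open.

\begin{claim}\label{claim:verifier}
Let $x$ be typical. If $x$ is accepted then $x\in P$. If $x\in P$ has a certificate then $x$ is accepted.
\end{claim}

\begin{proof}
A constraint that is closed has $\slack_j(x)\ge e(r)-\err_r(x)\ge0$. This proves the first statement.

Let $J^*$ be a certificate. If $j$ survives step 1 with residual $r$, then
\begin{equation}\label{eq:open}
\slack_j(x)<2e(r)=\frac{q_0\,\tau(r)}{2\Gamma}.
\end{equation}
Hence $\tau(r_j(J^*))<\tau(r)/2$, so $J^*$ qualifies in step 2 and the procedure does not reject there. A constraint that is open at the start of iteration $t$ has $\tau(r)\le2^{B-t+1}$. Since $\slack_j(x)\ge\frac12$ and $q_0\le2^L$, inequality \eqref{eq:open} is impossible at $t=B'$.
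\end{proof}

\subsection{Fooling the verifier}

Fix also the coordinates outside $T$, and regard $x$ as a function of the $N=2\ell n$ bits that define $\bz$.

A \emph{transcript} $\pi$ lists $J_1,\dots,J_{B'}$ and the values $a_i\cdot x$ for $i\in\bigcup_tJ_t$. There are $2^{\poly(L)}$ transcripts. Let $G_\pi$ indicate that the listed values are correct. Keeping the partial sums computes $G_\pi$ by a read-once branching program of width $2^{\poly(L)}$.

If $r=a_j-\sum_{i\in J}\alpha_ia_i$, then
\[
\slack_j(x)+\err_r(x)=b_j-\sum_{i\in J}\alpha_i\,(a_i\cdot x)-\big(r\cdot x-\err_r(x)\big).
\]
The last bracket depends on $x_T$ only through $\head(r)$. So once we substitute the values listed in $\pi$, each statement ``$j$ is open in step 2 of iteration $t$'' depends on $\poly(L)$ bits. The verifier accepts with transcript $\pi$ exactly when $G_\pi=1$ and the following hold:
\begin{itemize}
\item for each $t$, every $j$ whose tail norm is not halved by $J_t$ is closed at that time;
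\item for each $t$ and each $J$ preceding $J_t$, some $j$ whose tail norm is not halved by $J$ is open at that time;
\item no constraint is open at the end.
\end{itemize}
These conditions form a depth-three circuit $F_\pi$ of size $2^{\poly(L)}$. The verifier is deterministic, so its acceptance indicator is
\[
\mathrm{Acc}=\sum_\pi G_\pi F_\pi.
\]

Take $\varphi_\pi\le F_\pi$ from Fact~\ref{fact:braverman}, with $\varepsilon$ equal to $\zeta$ divided by the number of transcripts. Its degree is $D=\poly(L)$. Since $\E|\varphi_\pi|\le2$, its Fourier coefficients have total magnitude at most $2(N+1)^D=2^{\poly(L)}$. The product of $G_\pi$ with a parity is a difference of two branching programs of twice the width. So for large $C_2$,
\[
\E_{\rm pseudo}[\mathrm{Acc}]\ge\sum_\pi\E_{\rm pseudo}[G_\pi\varphi_\pi]\ge\sum_\pi\E_{\rm unif}[G_\pi\varphi_\pi]-\zeta\ge\E_{\rm unif}[\mathrm{Acc}]-2\zeta,
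\]
where the subscripts refer to the distribution of the $N$ bits.

Let $\mathrm{Bad}=\sum_{r\in\calR}\mathbf 1[|\err_r|>e(r)]$. Each term is a branching program of width $2^{\poly(L)}$, because $2^{B'+1}\err_r$ is a sum of integers of $\poly(L)$ bits. So $\E_{\rm pseudo}[\mathrm{Bad}]\le\E_{\rm unif}[\mathrm{Bad}]+\zeta$.

Uniform bits give a point within total variation distance $nQ2^{-2\ell}\le2^{-\ell}$ of uniform. Now average over the coordinates outside $T$. By \eqref{eq:count} and \eqref{eq:hoeffding}, $\E_{\rm unif}[\mathrm{Bad}]=O(\zeta)$. By Claim~\ref{claim:verifier} and Theorem~\ref{thm:cert}, $\E_{\rm unif}[\mathrm{Acc}]\ge\mu-O(\zeta)$. Finally, Claim~\ref{claim:verifier} gives $\mathbf 1_P\ge\mathrm{Acc}-\mathrm{Bad}$ pointwise. This proves Lemma~\ref{lem:round}. \qed

\section{The structure theorem for discrete Gaussians}\label{sec:structure}

This section and the next are independent of the earlier parameter choices. Our core technical result is the following.

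\begin{theorem}[Structure theorem]\label{thm:structure}
There is an absolute constant $C_0$ with the following property. Let $P$ be an $m$-facet polytope with normals $a_j\in\Z^n$ satisfying $\|a_j\|\le2^B$, where $B\ge1$. Let $\beta\in(0,1)$, $k=\lceil\log(4nm/\beta)\rceil$ and $R\ge C_0Bk^2$. Let $\mu$ be a discrete Gaussian on $\Z^n$ with any center $c$ and width $s\ge R^{200}$. Then for all $x\in P\cap\Z^n$ outside a set of $\mu$-measure $\beta$, there is a subspace $V$ with $\dim V\le R$ and
\[
s\cdot\dist(a_j,V)\le R^{200}\,\slack_j(x)\qquad\text{for all }j\in[m].
\]
\end{theorem}

\subsection{Saturated subspaces}

A rational subspace $V$ is \emph{saturated} if $\dist(z,V)\ge\frac12$ for every $z\in\Z^n\setminus V$. Its \emph{size} is $\dim V+\log\det V$. The zero subspace is saturated and has size $0$.

\begin{lemma}\label{lem:saturate}
For every rational $V$ and every $j$, some saturated subspace contains $V$ and $a_j$ and has size at most $B+1$ more than that of $V$.
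\end{lemma}

\begin{proof}
By \eqref{eq:det}, adjoining $a_j$ adds at most $B+1$ to the size. While some integer vector outside the subspace is within distance $\frac12$ of it, adjoin that vector. This raises the dimension by one and at least halves the determinant, so the size does not increase.
\end{proof}

The next lemma is the usual comparison of a noisy discrete Gaussian with a continuous one \cite{MR07,Reg09}. The point is that saturation makes polylogarithmic noise sufficient.

\begin{lemma}\label{lem:smooth}
Let $V$ be saturated of size at most $R$, and let $X\subseteq\Z^n$ be a coset of $\Lambda=\Z^n\cap V^\perp$. Draw $\bx$ from $\mu$ conditioned on $X$, and let $\by=\bx+R\bg$, where $\bg$ is a standard Gaussian in $V^\perp$. Then the density of $\by$ on the affine hull of $X$ is everywhere within a factor $1\pm0.03$ of that of a spherical Gaussian with variance $s_1^2=s^2+R^2$.
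\end{lemma}

\begin{proof}
By Poisson summation in one dimension, $\sum_{i\in\Z}e^{-\pi R(i-t)^2}$ is largest at $t=0$. So for every $v\in\R^n$,
\[
\sum_{z\in\Z^n}e^{-\pi R\|z-v\|^2}\le(1+3e^{-\pi R})^n\le2.
\]
Integrate this over a fundamental domain of $V\cap\Z^n$ in $V$, and group the vectors $z$ by their projections $w\in\Lambda^*$. We get
\[
R^{-\dim V/2}\sum_{w\in\Lambda^*}e^{-\pi R\|w\|^2}\le2\det V.
\]
Every nonzero $w\in\Lambda^*$ has norm at least $\frac12$, by saturation. Hence for $u\ge R+R^2$,
\begin{equation}\label{eq:dual}
\sum_{w\in\Lambda^*\setminus\{0\}}e^{-\pi u\|w\|^2}\le e^{-\pi R^2/4}\cdot2^{R+1}R^{R/2}\le0.01.
\end{equation}

Let $c'$ be the projection of $c$ onto the affine hull of $X$. Completing the square shows that the density of $\by$ at $y$ is proportional to
\[
e^{-\|y-c'\|^2/2s_1^2}\sum_{x\in X}e^{-\|x-y'\|^2/2r^2},
\]
where $r^{-2}=s^{-2}+R^{-2}$ and $y'$ is a convex combination of $y$ and $c'$. We have $2\pi r^2\ge\pi R^2\ge R+R^2$. By \eqref{eq:poisson} and \eqref{eq:dual}, the sum is within a factor $1\pm0.01$ of a constant. Normalizing gives the lemma.
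\end{proof}

\subsection{Thin and wide nodes}

A \emph{node} is a triple $(V,X,D)$. Here $V$ is saturated of size at most $R$, the set $X\subseteq\Z^n$ is a coset of $\Z^n\cap V^\perp$, and the \emph{cell} $D$ has the form
\[
D=\{x\in X:\ l_j\le a_j\cdot x\le u_j\text{ for all }j\},\qquad l_j\in\R\cup\{-\infty\},\quad u_j\le b_j.
\]
Put $\sigma_j=s_1\dist(a_j,V)$ and $\varepsilon=R^{-167}$. A point $x\in D$ is \emph{deep} if $a_j\cdot x\le u_j-\varepsilon\sigma_j$ for all $j$. A deep point satisfies the conclusion of Theorem~\ref{thm:structure} with this $V$.

A node is \emph{light} if $\mu(D)<e^{-R/2}\mu(X)$. A node that is not light is \emph{thin} if there are $j\in[m]$ and $I\subseteq\R$ with
\[
\mu(a_j\cdot x\in I\mid X)\le\tfrac1{16}\qquad\text{and}\qquad\mu(a_j\cdot x\notin I\mid D)\le\tfrac1{16}.
\]
All other nodes are \emph{wide}. We handle them with the following result, proved in Section~\ref{sec:relative}.

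\begin{proposition}[Relative anticoncentration]\label{prop:relative}
Let $A$ exceed a large absolute constant. Let $K=\{y:w_j\cdot y\le h_j\text{ for }j\in[M]\}$, where the $w_j$ are unit vectors, $M\le e^A$ and $\gamma(K)\ge e^{-A}$. Suppose that the barycenter $y_0=\E[\bg\mid\bg\in K]$ satisfies $h_j-w_j\cdot y_0\ge1/A$ for all $j$. Then
\[
\gamma\big(\{y:w_j\cdot y\le h_j-A^{-83}\text{ for all }j\}\big)\ge0.9\,\gamma(K).
\]
\end{proposition}

\begin{lemma}\label{lem:step}
At a wide node, the deep points carry at least half of $\mu(D)$.
\end{lemma}

\begin{proof}
Let $d=\mu(D)/\mu(X)\ge e^{-R/2}$. Take $\bx$ and $\by$ as in Lemma~\ref{lem:smooth}, and let $\gamma_X$ be the Gaussian that approximates $\by$. Under $\gamma_X$, the form $a_j\cdot y$ has standard deviation $\sigma_j$. For $t\in\R$, let $K_t$ be the set of $y$ in the affine hull of $X$ with
\[
l_j-t\sigma_j\le a_j\cdot y\le u_j+t\sigma_j\qquad\text{for all }j.
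\]
The inequalities with $\sigma_j=0$ hold on the whole affine hull, since $D$ is nonempty. Call the other finite inequalities \emph{walls}.

Put $\nu=R^2/s\le R^{-198}$. Call the noise \emph{small} if $|a_j\cdot(\by-\bx)|\le\nu\sigma_j$ for all $j$. This event is independent of $\bx$, and it fails with probability at most $2me^{-R^2/2}\le e^{-R}$. If $\bx\in D$ and the noise is small, then $\by\in K_\nu$. So Lemma~\ref{lem:smooth} gives $\gamma_X(K_\nu)\ge0.9d$.

Consider a wall of $K_\nu$, with normal $\pm a_j$, and let $Y$ be its slack divided by $\sigma_j$. We claim that $Y$ has mean more than $R^{-2}$ under $\gamma_X$ conditioned on $K_\nu$. Suppose not. By (G1) the tail function of $Y$ is log-concave. It equals $1$ at $0$, and by Markov's inequality it is at most $\frac12$ at $2R^{-2}$. So it is at most $2^{-R}$ at $2/R$.

Let $I$ consist of the values of $a_j\cdot x$ within $(2/R+\nu)\sigma_j$ of this wall. If $\bx\in D$, $a_j\cdot\bx\notin I$ and the noise is small, then $\by\in K_\nu$ and $Y>2/R$. Therefore
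\[
\Pr[\bx\in D,\ a_j\cdot\bx\notin I]\le2\cdot2^{-R}\le d/16.
\]
If $a_j\cdot\bx\in I$ and the noise is small, then $a_j\cdot\by$ lies in a fixed interval of length $O(\sigma_j/R)$. So $\Pr[a_j\cdot\bx\in I]=O(1/R)\le1/16$. The node is therefore thin, a contradiction.

We may thus apply Proposition~\ref{prop:relative} to $K_\nu$, in standardized coordinates, with $A=R^2$. Writing $\varepsilon_1=R^{-166}$, we obtain $\gamma_X(K_{\nu-\varepsilon_1})\ge0.81d$. If $\by\in K_{\nu-\varepsilon_1}$ and the noise is small, then $\bx\in K_{2\nu-\varepsilon_1}\subseteq K_{-\varepsilon}$, so $\bx$ is deep. This has probability at least $0.97\cdot0.81d-e^{-R}\ge d/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

We grow a tree of nodes from the root $(\{0\},\Z^n,P\cap\Z^n)$. For a node, let $w$ and $\theta$ be the numbers of its proper ancestors that are wide and thin, respectively. The node is a leaf if it is light, if $w=k$, or if $\theta=2k^2$. Otherwise we expand it as follows.
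\begin{itemize}
\item \emph{Thin node, witnessed by $(j,I)$.} Extend $V$ to a saturated $V'\ni a_j$ by Lemma~\ref{lem:saturate}. Partition $X$ into cosets $X'$ of $\Z^n\cap V'^\perp$. The children are the triples $(V',X',D\cap X')$.
\item \emph{Wide node.} Remove the deep points. For each $j$, let $D_j$ be the set of $x\in D$ for which $j$ is the first index with $a_j\cdot x>u_j-\varepsilon\sigma_j$. This is a cell, because $a_j\cdot x$ is an integer. The children are the triples $(V,X,D_j)$.
\end{itemize}
Every subspace in the tree has size at most $2k^2(B+1)\le R$, as required. Each point of $P\cap\Z^n$ is either deep at some wide node or lies in the cell of a leaf. So it suffices to bound the total measure of the leaf cells.

Assign to each node the three weights
\[
2^w\mu(D),\qquad m^{-w}\mu(X),\qquad2^\theta m^{-w/2}\sqrt{\mu(D)\mu(X)}.
\]
We check that for each weight, the sum over the children is at most the value at the parent. At a wide node this follows from Lemma~\ref{lem:step}, from the bound $m$ on the number of children, and from Cauchy--Schwarz, respectively. At a thin node the first two weights are preserved. For the third, note that $a_j\cdot x$ is constant on each $X'$. The children on which its value is in $I$ carry at most $\frac1{16}$ of $\mu(X)$. The others carry at most $\frac1{16}$ of $\mu(D)$. Cauchy--Schwarz on each group gives
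\[
\sum_{X'}\sqrt{\mu(D\cap X')\mu(X')}\le\big(\tfrac14+\tfrac14\big)\sqrt{\mu(D)\mu(X)}.
\]

So each weight sums to at most $1$ over the leaves. Recall that $m^k\le2^{k^2}$.
\begin{itemize}
\item By the first weight, the leaves with $w=k$ have total measure at most $2^{-k}$.
\item By the second, the light leaves have total measure at most $e^{-R/2}m^k\le2^{-k}$.
\item By the third, and since $\mu(D)\le\sqrt{\mu(D)\mu(X)}$, the leaves with $\theta=2k^2$ have total measure at most $2^{-2k^2}m^{k/2}\le2^{-k}$.
\end{itemize}
The sum is less than $\beta$. \qed

\section{Relative anticoncentration: proof of Proposition~\ref{prop:relative}}\label{sec:relative}

Let $K^{-t}$ be obtained by decreasing every $h_j$ by $t$. By log-concavity, it is enough to find a very weak lower bound on $\gamma(K^{-t})$ for some inverse-polynomial $t$. We get one by showing that most points of $K$ can be pushed inward by a translation taken from a short list.

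For a unit vector $v$ and $t>0$, Jensen's inequality gives $e^{tv\cdot y_0}\le\E[e^{tv\cdot\bg}]/\gamma(K)\le e^{t^2/2+A}$. Hence $\|y_0\|\le\sqrt{2A}$.

\subsection{Regular points}

Put $\kappa=A^{-10}$ and $\rho=\sqrt{1-\kappa^2}$. Call $y\in K$ \emph{regular} if
\begin{itemize}
\item[(a)] $|w_j\cdot y|\le A$ for all $j$;
\item[(b)] $\Pr[\rho y+\kappa\bg\in K]\ge e^{-A}/10$;
\item[(c)] the projection of $y$ onto the span of any $7A$ or fewer of the $w_j$ has norm at most $A^2$.
\end{itemize}
Condition (a) fails on a set of measure at most $2e^{A-A^2/2}$. By (G2), condition (c) fails on a set of measure at most $e^{8A^2-A^4/4}$. If $S\subseteq K$ is the set where (b) fails, then (G3) gives
\[
\gamma(S)^2\le\langle\mathbf 1_S,U_\rho\mathbf 1_S\rangle\le\langle\mathbf 1_S,U_\rho\mathbf 1_K\rangle\le\gamma(S)\,e^{-A}/10.
\]
So the regular points have measure at least $e^{-A}/2$.

Let $N(y)=\{j:h_j-w_j\cdot y\le\kappa^2\}$ be the set of nearly tight constraints.

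\begin{claim}\label{claim:hull}
If $y$ is regular, every convex combination of $\{w_j:j\in N(y)\}$ has norm more than $\kappa$.
\end{claim}

\begin{proof}
Suppose that $w=\sum_{j\in N(y)}\lambda_jw_j$ is a convex combination with $\|w\|\le\kappa$. Put $\Sigma=\sum_j\lambda_jw_jw_j^{\sf T}$. We first show that $\Sigma$ is close to having low rank.

By (b) and Gaussian tail bounds, with probability at least $e^{-A}/20$ we have
\[
\rho y+\kappa\bg\in K,\qquad|w\cdot\bg|\le\kappa A,\qquad|w_j\cdot\bg|\le A\text{ for all }j.
\]
On this event, (a) gives $\kappa\,w_j\cdot\bg\le\kappa^2+(1-\rho)A\le2\kappa^2A$ for all $j\in N(y)$. Therefore
\[
\sum_j\lambda_j|w_j\cdot\bg|=2\sum_j\lambda_j\max(w_j\cdot\bg,0)-w\cdot\bg\le5\kappa A,
\]
and so $\bg^{\sf T}\Sigma\bg\le\eta:=5\kappa A^2$. If $e_1,e_2,\dots$ are the eigenvalues of $\Sigma$, it follows that
\[
\frac{e^{-A}}{20}\le e^{1/2}\,\E\,e^{-\bg^{\sf T}\Sigma\bg/2\eta}=e^{1/2}\prod_i(1+e_i/\eta)^{-1/2}.
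\]
Since $\min(t,1)\le2\ln(1+t)$ for $t\ge0$, this gives $\sum_i\min(e_i/\eta,1)\le6A$. Let $\Pi$ project onto the eigenvectors with $e_i\ge\eta$. It has rank at most $6A$, and the other eigenvalues sum to at most $6A\eta$. Hence
\[
\sum_j\lambda_j\|w_j-\Pi w_j\|\le\sqrt{6A\eta}\le6A^{-7/2}.
\]

Apply Carath\'eodory's theorem to the points $(\Pi w_j,\|w_j-\Pi w_j\|)$. It gives a convex combination $w'$ of at most $6A+2$ of these $w_j$ with $\Pi w'=\Pi w$ and $\|w'-\Pi w'\|\le6A^{-7/2}$. So $\|w'\|\le7A^{-7/2}$, and (c) gives
\[
w'\cdot(y-y_0)\le7A^{-7/2}\big(A^2+\sqrt{2A}\big)\le14A^{-3/2}.
\]
But every $j\in N(y)$ has $w_j\cdot(y-y_0)\ge1/A-\kappa^2$, and so the same holds for $w'$. This is a contradiction for large $A$.
\end{proof}

\subsection{Pushing inward}

Let $y$ be regular with $N(y)\neq\emptyset$, and let $w$ be the point of least norm in the convex hull of $\{w_j:j\in N(y)\}$. Then $w_j\cdot w\ge\|w\|^2>\kappa^2$ for all $j\in N(y)$.

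We sparsify $w$ by Maurey's sampling argument \cite{Pis81}. The average of $k=\lceil4\kappa^{-4}\rceil$ independent samples from the convex combination has mean squared distance at most $1/k$ from $w$. So some average $\tilde w$ of $k$ normals has $\|\tilde w-w\|\le\kappa^2/2$, and hence $w_j\cdot\tilde w\ge\kappa^2/2$ for all $j\in N(y)$. If $N(y)=\emptyset$, take $\tilde w=0$.

Put $v=\frac{\kappa^2}{2}\tilde w$. At $y-v$, the constraints in $N(y)$ have slack at least $\kappa^4/4$, and the others have slack at least $\kappa^2/2$. So $y-v\in K^{-\kappa^4/4}$.

There are at most $M^k+1\le2e^{5A^{41}}$ possible vectors $v$. One of them therefore works for a set of points of measure at least $e^{-6A^{41}}$. By (G4),
\[
\gamma(K^{-\kappa^4/4})\ge e^{-13A^{41}}.
\]
Finally, let $t=4A^{-43}$. Then $K^{-A^{-83}}\supseteq(1-t)K+tK^{-\kappa^4/4}$, and (G1) gives
\[
\gamma(K^{-A^{-83}})\ge\gamma(K)\,e^{-13tA^{41}}=\gamma(K)\,e^{-52/A^2}\ge0.9\,\gamma(K).\qquad\qed
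\]

\section{Proving Theorem~\ref{thm:cert} using Theorem~\ref{thm:structure}}\label{sec:boxes}

We return to the parameters of Section~4. Let $\bx$ be uniform on the sub-box.

\pparagraph{Finding a discrete Gaussian inside the box.} Write $\bx_i=d_i\by_i+(\bx_i\bmod d_i)$ and condition on the remainders. Then $\by_i$ is uniform on an interval of between $q_0$ and $2q_0$ integers. Let $s=q_0/L^2\ge R^{200}$. Let $\mu_i$ be the discrete Gaussian of width $s$ centered at the midpoint of that interval, conditioned to lie in it. The conditioning changes it by $e^{-\Omega(L^4)}$ in total variation.

Every atom of $\mu_i$ is at most $1/s$. So the law of $\by_i$ is a mixture in which $\mu_i$ has weight $\alpha=1/(2L^2)$. Let $\bU$ be the set of coordinates drawn from this component. It contains each coordinate independently with probability $\alpha$. Given the remainders, the set $\bU$, and the coordinates outside it, $\by_{\bU}$ is within total variation distance $\zeta/4$ of a discrete Gaussian of width $s$.

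As inequalities in $\by_{\bU}$, the constraints have integer normals $\hat a_j|_{\bU}$ of norm at most $2^B$. Apply Theorem~\ref{thm:structure} with $\beta=\zeta/4$. Except with probability $\zeta/2$, either $\bx\notin P$, or there is a subspace $V$ of dimension at most $R$ within distance $\xi=R^{200}/s$ of all the vectors
\[
v_j=\hat a_j|_{\bU}\big/\slack_j(\bx).
\]

\pparagraph{Replacing the subspace by constraints.} Choose $J$ so that $\{\Pi_Vv_i\}_{i\in J}$ is a basis of maximum volume for the span of all the $\Pi_Vv_j$ (a barycentric spanner \cite{AK08}). Then $|J|\le R$. By Cramer's rule, $\Pi_Vv_j=\sum_{i\in J}c_{ji}\Pi_Vv_i$ with $|c_{ji}|\le1$. So
\[
\Big\|v_j-\sum_{i\in J}c_{ji}v_i\Big\|\le(R+1)\xi.
\]
Multiply through by $\slack_j(\bx)$. The coefficients of the vectors $\hat a_i|_{\bU}$ are then at most $2^{B+1}$ in magnitude. Rounding them to multiples of $2^{-B'}$ changes the vector by at most $R2^{B-B'}\le\xi/2$. Since $\slack_j(\bx)\ge\frac12$, we obtain a residual $r$ of $j$ modulo $J$ with
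\begin{equation}\label{eq:onU}
\|\hat r|_{\bU}\|\le(R+2)\,\xi\,\slack_j(\bx).
\end{equation}

\pparagraph{Passing from $\bU$ to all coordinates.} Fix $r\in\calR$ with $\tau(r)>0$, and let $\omega$ be the $H$-th largest of the $|\hat r_i|$. The numbers $\min(\hat r_i^2/\omega^2,1)$ lie in $[0,1]$ and sum to $H+\tau(r)^2/\omega^2$. By the Chernoff bound, their sum over $\bU$ is at least $\alpha/2$ times the total, except with probability $e^{-\alpha H/8}=e^{-\ell}$. In that case
\[
\tau(r)\le\sqrt{2/\alpha}\;\|\hat r|_{\bU}\|=2L\,\|\hat r|_{\bU}\|.
\]
The set $\calR$ does not depend on $\bU$. So by \eqref{eq:count}, this holds for all $r\in\calR$ at once, except with probability $\zeta/4$.

Combining this with \eqref{eq:onU}, we get for every $j$
\[
q_0\,\tau(r_j(J))\le2L^3(R+2)R^{200}\,\slack_j(\bx)\le\Gamma\cdot\slack_j(\bx).
\]
So $J$ is a certificate for $\bx$, and the total failure probability is less than $\zeta$. This proves Theorem~\ref{thm:cert}, and with it Theorems~\ref{thm:grid} and~\ref{thm:box}. \qed

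\end{document}
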